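# Matroid Intersection in $\tilde O(\sqrt r)$ Rounds, and the Round Complexity of Approximating It

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many adaptive rounds of polynomially many oracle queries are needed to intersect two matroids on $n$ elements, where the optimum has size $r$. We show that a $(1-\varepsilon)$-approximation takes $\tilde\Theta(1/\varepsilon)$ rounds of rank queries for every $\varepsilon\ge n^{-1/3}$. The upper bound holds for all $\varepsilon$. We also give exact algorithms with $\tilde O(\sqrt r)$ rounds of rank queries or $\tilde O(n^{1/6}\sqrt r)$ rounds of independence queries, and extend them to weights. In terms of $n$, this improves the best known exponents from $2/3$ to $1/2$ and from $7/9$ to $2/3$. The starting point is the $\ell_\infty$ smoothing of the Lovász extension that Chakrabarty, Graur, Jiang and Sidford used for parallel submodular minimization.

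## 1. Introduction

Let $M_1,M_2$ be matroids on a set $E$ of size $n\ge2$, and let $r\ge1$ be the maximum size of a common independent set. In one *round*, an algorithm makes $\mathrm{poly}(n)$ simultaneous queries to the rank oracles, or to the weaker independence oracles. Computation between rounds is not charged. Ours is polynomial, given real arithmetic and exponential random variables. "With high probability" (whp) means with probability at least $1-n^{-a}$ for any fixed $a$. The notation $\tilde O$ hides powers of $\log n$, and $\log$ is base 2.

### Previous results

Chakrabarty, Chen and Khanna [CCK21] proved that exact matroid intersection needs $\tilde\Omega(n^{1/3})$ rounds, even with rank oracles. Blikstad [Bli22] gave the first sublinear algorithms. The best bounds are due to Blikstad and Tu [BT25] and to Khanna, Putterman and Song [KPS26].

| Problem | Oracle | Previous best | This paper |
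|---|---|---|---|
| $(1-\varepsilon)$-approximate | rank | $O(n/(r\varepsilon^2))$ [BT25] | $\tilde O(1/\varepsilon)$ |
| exact | rank | $O((nr)^{1/3})\le O(n^{2/3})$ [BT25] | $\tilde O(\sqrt r)$ |
| exact | independence | $\tilde O(n^{7/9})$ [KPS26] | $\tilde O(n^{1/6}\sqrt r)\le\tilde O(n^{2/3})$ |
| exact, weights at most $W$ | rank | $O((nr)^{1/3}\log(Wr))$ [BT25] | $\tilde O(\sqrt r\log(2W))$ |

The dependence $1/\varepsilon^2$ also appears in the Frank–Wolfe method of [CLS+19] and in the streaming auction of [HK26]. Frank–Wolfe gives only a fractional solution. Blikstad and Tu point out that no efficient parallel rounding procedure was known, so the continuous approach did not yield exact parallel algorithms.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1)$, a common independent set of size at least $(1-\varepsilon)r$ can be found whp in $O(\varepsilon^{-1}\log^5 n)$ rounds of rank queries.

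**Theorem 2.** Every algorithm that makes $\mathrm{poly}(n)$ rank queries and outputs a number in $[(1-\varepsilon)r,r]$ with probability at least $2/3$ needs $\Omega(\min\{1/\varepsilon,(n/\log n)^{1/3}\})$ rounds.

**Theorem 3.** Let $w\in\mathbb Z^E$ with $\|w\|_\infty\le W$, where $W\ge1$. A maximum-weight common independent set can be found whp in
$$O\big(\sqrt{br}\,\log^{3/2}n\,\log(nW)\big)$$
rounds. Here $b=1$ for rank oracles and $b=O((n\log n)^{1/3})$ for independence oracles.

Theorems 1 and 2 determine the rank-oracle round complexity of approximation, up to logarithmic factors, for all $\varepsilon\ge n^{-1/3}$. They do not determine it for the exact problem, which now lies between $\tilde\Omega(n^{1/3})$ and $\tilde O(n^{1/2})$. Our algorithms are randomized, whereas the parallel algorithms of [BT25] are deterministic.

### Method and credits

The key idea of [CGJS23] is that the Lovász extension is Lipschitz in $\ell_\infty$. Randomized smoothing [DBW12] therefore distorts it only in proportion to the *largest coordinate* of the noise, and one round of queries evaluates the smoothed gradient. We apply this to matroid rank functions, in three steps.

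1. With exponential noise, as in [KV05], the smoothed function satisfies a local smoothness inequality like that of the softmax. This gives a saddle-point solver with $\tilde O(1/\varepsilon)$ rounds. The solver adapts Sherman's coupled regularizer [She17] and optimistic updates [RS13].
2. We use the solver to optimize linear objectives to high precision, while letting the two matroids' solutions drift slightly apart.
3. Random objectives then push the solution onto faces whose blocks form a forest, where rounding needs no queries. The girth-doubling argument comes from [FGT16], and was developed for matroids in [GT17, GGR22]. Those works use exact optimization. We show that step 2 is enough.

The final augmentation step is classical [Fra81, FZ95, SI95, BT25]. Theorem 2 uses the layer-by-layer hiding method of [CCK21], who proved an analogous $\tilde\Omega(1/\varepsilon)$ bound for additive approximation of submodular minimization.

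## 2. Greedy steps and the main proposition

The *greedy base* for an order $e_1,\dots,e_n$ consists of those $e_i$ at which the rank of the prefix increases. A *greedy step* computes the greedy bases of $M_1$ and $M_2$ for $\mathrm{poly}(n)$ orders at once.

A greedy step takes one round of rank queries [KUW88]. For independence oracles we use [KPS26, Theorem 1.1]: a base of any $n$-element matroid can be found whp in $O((n\log n)^{1/3})$ rounds. We run this on all prefixes in parallel, with parallel repetition to reduce the failure probability. Thus a greedy step takes $b$ rounds, with $b$ as in Theorem 3. For the truncation to rank $k$, keep the first $k$ selected elements.

Sections 3–6 prove the following.

**Proposition 4.** Let $M_1,M_2$ have rank $r$ and a common base. Let $\|w\|_\infty\le W$, where $1\le W\le2^n$, and let $1/(2n)\le\varepsilon\le1$. In $O(\varepsilon^{-1}\log^3n\log^2(nW))$ greedy steps one can find whp bases $B_j$ of $M_j$ and vectors $\tilde x^j\in\mathbb R^E$, for $j=1,2$, such that:

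1. $|B_1\triangle B_2|\le\varepsilon r$;
2. $B_j$ is a maximum-weight base of $M_j$ for $\tilde x^j$;
3. $0\le\tilde x^1+\tilde x^2-w\le 2/(3n)$ coordinatewise.

Each randomized subroutine is called polynomially many times, and its failure probability can be made any inverse polynomial. A union bound therefore covers all calls.

## 3. Smoothing the greedy algorithm

Let $N$ be a matroid of rank $\rho$ on a set $U$. We identify sets with their indicator vectors and square vectors coordinatewise. The function
$$h(z)=\max\{\langle z,B\rangle: B\text{ a base of }N\}$$
is the Lovász extension of the rank function. Let $\xi\in\mathbb R^U$ have independent exponential coordinates of mean 1. Let $B(z+\xi)$ be the maximum-weight base for $z+\xi$, which is almost surely unique. Define
$$F(z)=\mathbb E\,h(z+\xi),\qquad y(z)=\mathbb E\,B(z+\xi).$$

**Lemma 5.** For all $z,v\in\mathbb R^U$:

- (a) $h(z)\le F(z)\le h(z)+\rho(1+\ln|U|)$.
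- (b) $F(z+v)\ge F(z)+\langle y(z),v\rangle$.
- (c) If $\|v\|_\infty\le\frac12$, then $F(z+v)\le F(z)+\langle y(z),v+2v^2\rangle$.

*Proof.* Part (a) follows from $\xi\ge0$ and $\mathbb E\|\xi\|_\infty=\sum_{i\le|U|}1/i$. For (b), take expectations in $h(z+v+\xi)\ge h(z+\xi)+\langle v,B(z+\xi)\rangle$.

For (c), define
$$\theta_e(z)=\max_{\text{circuits }C\ni e}\ \min_{f\in C-e}z_f,$$
with $\max\emptyset=-\infty$ and $\min\emptyset=+\infty$. This threshold is nondecreasing in $z$ and does not depend on $z_e$. By the greedy algorithm, $e$ is in every maximum-weight base if $z_e>\theta_e(z)$, and in none if $z_e<\theta_e(z)$. Hence for every real $t$,
$$h(z+t\mathbf 1_e)-h(z)=\int_0^t\mathbf 1[z_e+s>\theta_e(z)]\,ds.\tag{1}$$

Suppose $v\ge0$, and add its coordinates to $z$ one at a time. The thresholds only rise, so (1) gives
$$h(z+v)-h(z)\le\sum_e\big(h(z+v_e\mathbf 1_e)-h(z)\big).$$
The same holds for $v\le0$, since the thresholds only fall and the integrals are negatively oriented.

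For general $v$, the point $z+v$ is the midpoint of $z+2\max(v,0)$ and $z+2\min(v,0)$. Convexity then gives
$$h(z+v)-h(z)\le\tfrac12\sum_e\big(h(z+2v_e\mathbf 1_e)-h(z)\big).$$
Apply this at $z+\xi$ and take expectations:
$$F(z+v)-F(z)\le\tfrac12\sum_e\int_0^{2v_e}q_e(s)\,ds,\qquad q_e(s)=\Pr[z_e+\xi_e+s>\theta_e(z+\xi)].$$

We have $q_e(0)=y_e(z)$. Condition on all noise coordinates except $\xi_e$. The exponential tail gives $q_e(s)\le \exp(s)q_e(0)$ for $s\ge0$, and $q_e(s)\ge \exp(s)q_e(0)$ for $s\le0$. For either sign of $v_e$, the integral is therefore at most $y_e(z)(\exp(2v_e)-1)$. Finally, $\exp(t)-1\le t+t^2$ for $|t|\le1$. ∎

The quadratic term in (c) is weighted by $y(z)$, whose total mass is $\rho$. This is why our errors scale with $r$ rather than $n$.

## 4. A saddle-point solver

Let $N_1,N_2$ be matroids of rank $r$ on $E$, accessed through greedy steps. Apply Section 3 to $N=N_1\oplus N_2$ on two copies of $E$. For $z=(z^1,z^2)$ put
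$$Az=z^1-z^2,\qquad Sz=z^1+z^2.$$
Thus $A^\top u=(u,-u)$ and $S^\top u=(u,u)$.

A *mixture* is an explicitly listed convex combination of $\mathrm{poly}(n)$ bases of $N$. We identify it with its mean $Y$, so $\|Y\|_1=2r$. Its *mismatch* is $\|AY\|_1$.

**Lemma 6.** Let $c\in\mathbb R^E\times\mathbb R^E$ be arbitrary, let $\|d\|_1\le2r$, and let $1/\mathrm{poly}(n)\le\alpha\le1$. In $O(\alpha^{-1}\log n)$ greedy steps one can find whp a mixture $\bar Y$ and $\bar u\in[-1,1]^E$ such that
$$h(c+A^\top\bar u)-\langle\bar u,d\rangle-\langle c,\bar Y\rangle+\|A\bar Y-d\|_1\le\alpha r.\tag{2}$$

*Proof.* Put $\eta=1/80$ and $u_0=0$. We choose $T=O(\alpha^{-1}\log n)$ and $q=\mathrm{poly}(n)$ below. For $t=0,\dots,T$, do the following.

1. Set $z_t=\eta\big(tc+A^\top\sum_{s=1}^tu_s-S^\top u_t^2\big)$.
2. In one greedy step, draw $q$ independent samples of $B(z_t+\xi)$. Let $Y_t$ be their average, and put $g_t=AY_t-d$ and $m_t=SY_t$.
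3. Let $u_{t+1}$ minimize, over $[-1,1]^E$, the separable convex quadratic
$$\phi_t(u)=\Big\langle u,\ g_t+\sum_{s=1}^tg_s\Big\rangle+\langle m_t,u^2\rangle.$$

Output $\bar Y=\frac1T\sum_{t=1}^TY_t$ and $\bar u=\frac1T\sum_{t=1}^Tu_t$.

*Sampling error.* For $t\ge1$, a sampled base $B$ has maximum weight for $c+\omega$, where $\omega=(z_t+\xi)/(\eta t)-c$. Since $\|\omega\|_\infty\le2+80\|\xi\|_\infty$,
$$0\le h(c)-\langle c,B\rangle\le4r(2+80\|\xi\|_\infty).$$
Given the past, $\langle c,B\rangle$ therefore has variance $\mathrm{poly}(n)$, however large $c$ is. By Chebyshev's inequality, a polynomial $q$ ensures whp that
$$\|Y_t-y(z_t)\|_1\le\frac1{31T}\quad(t\ge0),\qquad|\langle c,Y_t-y(z_t)\rangle|\le\frac1{31T}\quad(t\ge1).\tag{3}$$
Assume (3) from now on.

*One iteration.* Write $\delta_t=u_{t+1}-u_t$ and $\phi_t^*=\phi_t(u_{t+1})$. Define
$$\Phi_t=F(z_t)/\eta-\phi_t^*+\langle u_{t+1},g_t\rangle+\big\langle m_t,\ u_t^2+\tfrac12\delta_t^2\big\rangle.$$
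We claim that for $t\ge1$,
$$\Phi_t-\Phi_{t-1}\le\langle c,Y_t\rangle+\langle u_t,d\rangle+1/T.\tag{4}$$

To prove it, put
$$p=(z_t-z_{t-1})/\eta=c+A^\top u_t-S^\top(u_t^2-u_{t-1}^2),$$
$$v=-A^\top\delta_t+S^\top\big(u_{t-1}^2-u_{t+1}^2+\tfrac12\delta_t^2\big).$$
On each copy of $E$ we have $|v|\le4|\delta_t|+2|\delta_{t-1}|\le12$, and hence $v^2\le20(\delta_t^2+\delta_{t-1}^2)$. It follows that
$$2\eta\langle Y_{t-1},v^2\rangle\le\tfrac12\langle m_{t-1},\delta_t^2+\delta_{t-1}^2\rangle.\tag{5}$$

Bound $F(z_{t-1}+\eta v)$ from below by Lemma 5(b) at $z_t$, and from above by Lemma 5(c) at $z_{t-1}$. This gives
$$\frac{F(z_t)-F(z_{t-1})}\eta\le\langle y(z_t),p-v\rangle+\langle y(z_{t-1}),v+2\eta v^2\rangle.$$
We have $\|p-v-c\|_\infty\le14$ and $\|v+2\eta v^2\|_\infty\le16$. By (3), replacing the means by the sample averages costs at most $1/T$. Thus
$$\begin{aligned}\frac{F(z_t)-F(z_{t-1})}\eta\le{}&\langle c,Y_t\rangle+\langle u_t,g_t+d\rangle-\langle m_t,u_t^2-u_{t-1}^2\rangle\\&-\langle Y_t-Y_{t-1},v\rangle+2\eta\langle Y_{t-1},v^2\rangle+1/T.\end{aligned}\tag{6}$$

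First-order optimality of $u_t$ gives $\phi_{t-1}(u_{t+1})\ge\phi_{t-1}^*+\langle m_{t-1},\delta_t^2\rangle$. Expanding $\phi_t-\phi_{t-1}$ at $u_{t+1}$, we get
$$\phi_{t-1}^*-\phi_t^*\le-\langle m_{t-1},\delta_t^2\rangle-\langle u_{t+1},2g_t-g_{t-1}\rangle-\langle m_t-m_{t-1},u_{t+1}^2\rangle.\tag{7}$$

Substitute (6) and (7) into $\Phi_t-\Phi_{t-1}$. The result is the right side of (4) plus
$$\begin{aligned}&\Big[-\langle\delta_t,g_t-g_{t-1}\rangle+\big\langle m_t-m_{t-1},\,u_{t-1}^2-u_{t+1}^2+\tfrac12\delta_t^2\big\rangle-\langle Y_t-Y_{t-1},v\rangle\Big]\\&\quad+\Big[2\eta\langle Y_{t-1},v^2\rangle-\tfrac12\langle m_{t-1},\delta_t^2+\delta_{t-1}^2\rangle\Big].\end{aligned}$$
The first bracket is zero by the definition of $v$. The second is nonpositive by (5). This proves (4).

*Summation.* By Lemma 5(a),
$$\Phi_0=F(0)/\eta-\tfrac12\langle m_0,u_1^2\rangle\le160r(1+\ln 2n).$$
At time $T$ we have $F(z_T)/\eta\ge h(z_T/\eta)\ge T\,h(c+A^\top\bar u)-2r$. Also $\|g_T\|_1\le4r$ and $\|m_T\|_1=2r$. Evaluating $\phi_T$ at $-\operatorname{sign}(A\bar Y-d)$ gives $\phi_T^*\le-T\|A\bar Y-d\|_1+6r$. Therefore
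$$\Phi_T\ge T\big(h(c+A^\top\bar u)+\|A\bar Y-d\|_1\big)-12r.$$
Summing (4), the left side of (2) is at most $\big(160(1+\ln2n)+13\big)r/T$. This is at most $\alpha r$ for a suitable $T=O(\alpha^{-1}\log n)$. ∎

## 5. High precision at the cost of a small mismatch

Define $\operatorname{loss}(x,Y)=h(x)-\langle x,Y\rangle\ge0$. The next lemma halves a bound on the loss. Neither its cost nor the added mismatch depends on how small that bound is.

**Lemma 7.** Suppose $Y$ is a mixture with $\operatorname{loss}(x,Y)\le\Lambda$, where $\Lambda>0$. For $\alpha$ as in Lemma 6, $O(\alpha^{-1}\log n)$ greedy steps find whp a vector $x'$ and a mixture $Y'$ with
$$Sx'=Sx,\qquad\operatorname{loss}(x',Y')\le\Lambda/2,\qquad\|AY'-AY\|_1\le\alpha r.$$

*Proof.* Let $\lambda=2\Lambda/(\alpha r)$. Apply Lemma 6 with $c=x/\lambda$, $d=AY$ and accuracy $\alpha/4$, obtaining $Y'$ and $u$. Set $x'=x+\lambda A^\top u$, so that $Sx'=Sx$. Multiplying (2) by $\lambda$ gives
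$$h(x')-\lambda\langle u,d\rangle-\langle x,Y'\rangle+\lambda\|AY'-d\|_1\le\Lambda/2.\tag{8}$$

Since $\|u\|_\infty\le1$, we have $\langle x',Y'\rangle\ge\langle x,Y'\rangle+\lambda\langle u,d\rangle-\lambda\|AY'-d\|_1$. With (8), this gives the loss bound.

For the mismatch, note that
$$h(x')-\lambda\langle u,d\rangle\ge\langle x',Y\rangle-\lambda\langle u,AY\rangle=\langle x,Y\rangle\ge h(x)-\Lambda\ge\langle x,Y'\rangle-\Lambda.$$
So (8) yields $\|AY'-d\|_1\le3\Lambda/(2\lambda)\le\alpha r$. ∎

We use this to move to smaller faces of the base polytopes. For a matroid $M$ and an ordered partition $\Pi=(C_1,\dots,C_k)$ of $E$ into nonempty blocks, let $U_i=C_1\cup\dots\cup C_i$ and
$$M[\Pi]=\bigoplus_i\,(M|U_i)/U_{i-1}.$$
The following are standard consequences of the greedy algorithm.

- **(F1)** The bases of $M[\Pi]$ are the bases $B$ of $M$ with $|B\cap U_i|=\operatorname{rk}(U_i)$ for all $i$.
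- **(F2)** A greedy base of $M[\Pi]$ is obtained by running greedy in $M$ block by block, using the given order within each block.
- **(F3)** If $x$ is constant on blocks and strictly decreasing from block to block, then the maximum-weight bases of $M$ for $x$ are exactly the bases of $M[\Pi]$.

A *refinement* $\Pi'$ of $\Pi$ splits each block into consecutive blocks. By (F1), every base of $M[\Pi']$ is a base of $M[\Pi]$.

A *state* is a triple $(\Pi_1,\Pi_2,Y)$, where $Y$ is a mixture for $M_1[\Pi_1]\oplus M_2[\Pi_2]$.

**Lemma 8.** Suppose we are given a state, a vector $w$ with $\|w\|_\infty\le W$, where $1\le W\le2^{\mathrm{poly}(n)}$, and $1/\mathrm{poly}(n)\le\beta\le1$. In $O(\beta^{-1}\log n\log^2(nW))$ greedy steps one can find whp a state $(\Pi_1',\Pi_2',Y')$ and a splitting $w=x^1+x^2$ such that:

- $\Pi_j'$ is obtained by sorting each block of $\Pi_j$ by decreasing $x^j$ and cutting it into intervals;
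- $x^j$ varies by at most $1/(3n)$ on each block of $\Pi_j'$;
- the mismatch increases by at most $\beta r$.

*Proof.* Work in $N_j=M_j[\Pi_j]$, using (F2). Put $\gamma=1/(3n^2)$ and $J=\lceil\log(48n^3W/\beta)\rceil$. Start from $x=(w,0)$, whose loss is at most $2nW$. Apply Lemma 7 a total of $J$ times with $\alpha=\beta/(2J)$. This takes the stated number of steps. Afterwards $Sx=w$, the loss is at most $\beta\gamma/8$, and the mismatch has grown by at most $\beta r/2$.

Every base in the mixture has nonnegative loss. By Markov's inequality, those with loss greater than $\gamma$ have total coefficient at most $\beta/8$. Delete them and renormalize to obtain $Y'$. This changes the mean by at most $4r\cdot\beta/8=\beta r/2$ in $\ell_1$.

Sort each block of $\Pi_j$ by decreasing $x^j$, and cut wherever consecutive values differ by more than $\gamma$. On each new block, $x^j$ varies by at most $n\gamma=1/(3n)$.

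It remains to show that, for each surviving pair $(B_1,B_2)$, the set $B_j$ is a base of $M_j[\Pi_j']$. Suppose not. By (F1), some old block $C$ has an initial segment $C'$, ending at a cut, that $B_j\cap C'$ does not span in $N_j$. Then some $e\in C'\setminus B_j$ has an element $f\in C\setminus C'$ in its fundamental circuit. The base $B_j-f+e$ of $N_j$ is heavier than $B_j$ by more than $\gamma$. This contradicts the pair having loss at most $\gamma$. ∎

## 6. Rounding

The *block graph* of a state is a bipartite multigraph. Its vertices are the blocks of $\Pi_1$ on one side and those of $\Pi_2$ on the other. Each $e\in E$ is an edge joining the two blocks that contain it. The graph has $n$ edges and at most $2n$ vertices. Two parallel edges count as a cycle of length 2.

**Lemma 9.** Let $g\in\{1,2,4,\dots\}$, and suppose the block graph $\Gamma$ has no cycle of length at most $g$. Draw $w$ uniformly from $\{1,\dots,K\}^E$. With probability at least $1-(2n)^4/K$, every valid output of Lemma 8 for $w$ has a block graph with no cycle of length at most $2g$.

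*Proof.* A *closed trail* is a nonempty closed walk with distinct edges. We first show that $\Gamma$ has at most $(2n)^4$ closed trails of length at most $2g$. This is clear for $g=1$.

For $g\ge2$, cut such a trail into four possibly empty pieces of length at most $g/2$. Each piece is a path, because $\Gamma$ has no short cycle. Each piece is also determined by its endpoints, since two different such paths would contain a cycle of length at most $g$. So four vertices determine the trail.

A closed trail $e_1,\dots,e_k$ has even length. Its alternating sum $\sum_i(-1)^iw_{e_i}$ is zero with probability at most $1/K$. Thus, with the stated probability, this sum is a nonzero integer for every closed trail of length at most $2g$.

Suppose the new block graph has a cycle $e_1,\dots,e_k$ with $k\le2g$. Because the partitions were refined, these edges form a closed trail in $\Gamma$. Pair the edges of the cycle at its $\Pi_1'$-vertices. This shows $|\sum_i(-1)^ix^1_{e_i}|\le k/(6n)$. Pairing at the other vertices gives the same bound for $x^2$. Since $w=x^1+x^2$ and $k\le n$, the alternating sum of $w$ has absolute value at most $1/3$, a contradiction. ∎

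**Lemma 10.** If the block graph of a state is a forest, then without queries one can find bases $B_j$ of $M_j[\Pi_j]$ with $|B_1\triangle B_2|\le\|AY\|_1$.

*Proof.* For a block $C$ of $\Pi_j$, let $\nu_C$ be the distribution of $B_j\cap C$ under the mixture. Since $M_j[\Pi_j]$ is a direct sum, any choice of one set $X_C$ from the support of each $\nu_C$ gives a base of each of the two matroids.

Root each tree and draw $X_C\sim\nu_C$ at the root. Suppose a parent has been sampled from its own distribution, and edge $e$ joins it to a child $C$. The probabilities of containing $e$ at the two ends are $Y^1_e$ and $Y^2_e$, in some order. Given the parent's indicator of $e$, draw the child's indicator so that it has the correct marginal and the two disagree with probability $|Y^1_e-Y^2_e|$. Then draw $X_C$ from $\nu_C$ conditioned on that indicator.

By induction, every $X_C$ has distribution $\nu_C$. Therefore $\mathbb E|B_1\triangle B_2|=\|AY\|_1$. Dynamic programming on the forest finds a choice from the listed supports that is at least this good. ∎

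*Proof of Proposition 4.* Let $\ell=\lceil\log n\rceil$ and $\beta=\varepsilon/(\ell+2)$.

1. Start with the one-block partitions. Apply Lemma 6 with $c=0$, $d=0$ and $\alpha=\beta$. A common base shows that $h(A^\top\bar u)\ge0$, so the mismatch is at most $\beta r$.
2. Apply Lemma 8 with the given $w$. Obtain $\tilde x^j$ by replacing $x^j$ on each new block with its maximum there. Conclusion 3 holds. By (F3), conclusion 2 holds for all bases of this state and of every later state.
3. Apply Lemma 8 another $\ell$ times, each time with fresh random weights as in Lemma 9, where $K$ is a large polynomial in $n$. A bipartite graph has no cycle of length 1. Hence whp the final block graph has no cycle of length at most $2^\ell\ge n$, so it is a forest.
4. Apply Lemma 10. The mismatch is at most $(\ell+2)\beta r=\varepsilon r$, which gives conclusion 1.

The total number of greedy steps is $O(\ell\beta^{-1}\log n\log^2(nW))=O(\varepsilon^{-1}\log^3n\log^2(nW))$. ∎

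*Proof of Theorem 1.* We may assume $\varepsilon\ge1/(2n)$, since that value already forces an exact answer. For every $k\le n$ in parallel, run Proposition 4 with $w=0$ and $W=1$ on the truncations to rank $k$. Abort any run that fails or exceeds its round or query budget. In one more round, verify the sets $B_1\cap B_2$ and return the largest common independent one. The run with $k=r$ gives size at least $(1-\varepsilon)r$ whp. ∎

## 7. Exact algorithms

We include a proof of the classical weight-splitting augmentation. It uses the following case of the unique-matching lemma [Sch03, Theorem 39.13].

> Let $B$ be a base, and let $f_1,\dots,f_k\in B$ and $e_1,\dots,e_k\notin B$ be distinct. If $B-f_i+e_{i'}$ is a base for $i=i'$ and is not a base for $i<i'$, then making all $k$ exchanges gives a base.

**Lemma 11.** Suppose $M_1,M_2$ have a common base. Let $B_j$ be a maximum-weight base of $M_j$ for $x^j$, with $B_1\ne B_2$. One round of independence queries suffices to reduce $|B_1\triangle B_2|$ by 2, while changing $x^1,x^2$ so that their sum is preserved and both bases again have maximum weight.

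*Proof.* Query all single exchanges, and form a digraph on $E$ with the following arcs.

- If $B_1-f+e$ is a base of $M_1$, add $f\to e$ with length $x^1_f-x^1_e$.
- If $B_2-f+e$ is a base of $M_2$, add $e\to f$ with length $x^2_f-x^2_e$.

All lengths are nonnegative. Call the elements of $B_1\setminus B_2$ sources, and those of $B_2\setminus B_1$ sinks.

Let $R$ be the set reachable from the sources. Since no arc leaves $R$, we have $\operatorname{rk}_2(R)=|B_2\cap R|$ and $\operatorname{rk}_1(E\setminus R)=|B_1\setminus R|$. If $R$ contained no sink, then $|B_2\cap R|<|B_1\cap R|$, and these two ranks would sum to less than $|B_1|$. This is impossible when a common base exists.

Choose a shortest source-to-sink path, with the fewest arcs among such paths, and let $D$ be its length. Let $\pi_e$ be the minimum of $D$ and the distance from the sources to $e$. Replace $(x^1,x^2)$ by $(x^1+\pi,x^2-\pi)$. All arc lengths remain nonnegative, so both bases still have maximum weight. The path now has length zero and has no zero-length shortcut.

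By (F3), the maximum-weight bases of $M_j$ form a matroid. Apply the unique-matching lemma in this matroid, listing the $M_1$-arcs in path order and the $M_2$-arcs in reverse order. Making all exchanges on the path thus gives two maximum-weight bases.

By minimality, no interior vertex of the path is a source or sink, so each interior vertex changes membership in both bases. Each endpoint changes membership in exactly one. Hence $|B_1\triangle B_2|$ drops by 2. ∎

*Proof of Theorem 3.* Fix $1\le k\le r$ and truncate both matroids to rank $k$. Let
$$\tau_k=\sqrt{bk}\,\log^{3/2}n\,\log(nW).$$
We show how to find a maximum-weight common base in $O(\tau_k)$ rounds.

If $\tau_k>k$, take $x^1=w$ and $x^2=0$. Build maximum-weight bases one element per round, then apply Lemma 11 at most $k$ times.

Otherwise, apply Proposition 4 with $\varepsilon=\tau_k/k$. Its conditions on $\varepsilon$ and $W$ follow from $1\le\tau_k\le k\le n$. It takes $O(b\,\varepsilon^{-1}\log^3n\log^2(nW))=O(\tau_k)$ rounds. At most $\tau_k$ applications of Lemma 11 then give a common base $B$ that is optimal for $\tilde w=\tilde x^1+\tilde x^2$. For every common base $B'$,
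$$w(B')\le\tilde w(B')\le\tilde w(B)\le w(B)+2/3.$$
Since $w$ is integral, $B$ is optimal for $w$.

As $r$ is unknown, run all $k\le n$ in parallel, with deadline $C\tau_k$ for a suitable constant $C$. Stop when some run reaches its deadline without a verified common independent set of its size, or when all runs finish. Whp all runs with $k\le r$ succeed, so we stop after $O(\tau_r)$ rounds. Return the heaviest of their outputs and the empty set. ∎

## 8. The lower bound

*Proof of Theorem 2.* Let $Q=\mathrm{poly}(n)$ bound the total number of queries. For an integer $L\ge1$, put
$$s=\lceil8L\ln(20QL)\rceil,\qquad m=2Ls.$$
Choose the largest $L$ with $4L<1/\varepsilon$ and $4mL\le n$. If there is none, the claimed bound is a constant and is trivial. Otherwise $L=\Omega(\min\{1/\varepsilon,(n/\log n)^{1/3}\})$. We show that $L$ rounds do not suffice.

*The instances.* Take disjoint sets $V_1,\dots,V_L$ of size $4m$. Choose independent uniformly random subsets $K_t\subseteq V_t$ of size $2m$. For $1\le t<L$, let $D_t=K_t\cup(V_{t+1}\setminus K_{t+1})$. Define matroids $G_0,\dots,G_L$ by their independent sets $I$.

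- $G_0$, on $V_1$, requires $I\subseteq K_1$.
- For $1\le t<L$, $G_t$, on $V_t\cup V_{t+1}$, requires $|I|\le4m$ and $|I\cap D_t|\le2m+s$.
- $G_L$, on $V_L$, requires $|I|\le2m$ in the YES instance. In the NO instance it also requires $|I\cap K_L|\le m+s$.

Let $M_1$ be the direct sum of the even-indexed $G_t$, and $M_2$ the direct sum of the odd-indexed ones. Pad both with loops to $n$ elements.

In the YES instance, $\bigcup_tK_t$ is a common independent set of size $2mL$. The sets $V_1\setminus K_1,D_1,\dots,D_{L-1},K_L$ partition $\bigcup_tV_t$. So in the NO instance, every common independent set has size at most
$$(L-1)(2m+s)+m+s=\Big(1-\frac1{4L}\Big)2mL.$$
Since $\varepsilon<1/(4L)$, a correct output distinguishes the instances.

*Balanced queries.* Call $X$ *$t$-balanced* if $\big||X\cap K_t|-\frac12|X\cap V_t|\big|\le s/2$. By Hoeffding's inequality for sampling without replacement, a set chosen independently of $K_t$ fails this test with probability at most
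$$2\exp\big(-s^2/(4m)\big)=2\exp\big(-s/(8L)\big)\le\frac1{10QL}.$$

A matroid defined by $|I|\le a$ and $|I\cap D|\le a/2+s$ has rank function
$$\min\{|X|,\ a,\ |X\setminus D|+a/2+s\}.$$
If $|X\setminus D|\ge|X|/2-s$, the third term is at least the average of the first two. The rank is then the *uniform rank* $\min\{|X|,a\}$. Consequently, a query that is $t$-balanced for all $t\ge k$ has uniform rank in each of $G_k,\dots,G_L$, in both instances.

*Simulation.* Run an $L$-round algorithm as follows. In round $k$, answer using the true ranks in $G_0,\dots,G_{k-1}$ and the uniform ranks in $G_k,\dots,G_L$. These answers depend only on the queries and $K_1,\dots,K_k$, and are the same for YES and NO.

By induction, the queries of round $k$ are independent of $K_k,\dots,K_L$. By a union bound, with probability at least $9/10$, every query of every round $k$ is $t$-balanced for all $t\ge k$. On this event the simulation agrees with the real execution on both instances.

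The two output distributions are therefore within total variation distance $1/10$. Success probability $2/3$ on both instances would require distance at least $1/3$. ∎
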